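\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dC}{\mathbb C}
\newcommand{\dR}{\mathbb R}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dN}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\newcommand{\sA}{\mathsf A}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Absence of flat bands in perforated planar domains]{Absence of flat bands for Dirac operators with singular interactions and for periodically perforated planar domains}
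\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional Dirac operators with $\delta$-shell interactions on periodic curves. For non-critical confining interactions we prove that the spectrum is purely absolutely continuous on every connected periodic Lipschitz domain. The domain may have any finite number of holes per period cell, no symmetry is assumed, and arbitrary bounded periodic potentials are allowed. The critical confining interactions lead to the Dirichlet Laplacian. We prove that on the same domains every periodic magnetic Schr\"odinger operator with Dirichlet conditions has purely absolutely continuous spectrum, and likewise for Neumann conditions if the boundary is $C^1$. Such results were known for simply connected waveguides and under symmetry assumptions. As a consequence, a periodic array of holes removes all Landau levels from the point spectrum whenever the flux is rational. We also treat non-confining electrostatic and Lorentz scalar interactions on smooth doubly periodic curves.
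\end{abstract}

\maketitle

\section{Introduction}

One way to open a spectral gap in graphene is to drill a periodic array of holes into the sheet. In the continuum model such an antidot lattice is described by a Dirac operator with a confining singular interaction on a periodic family of curves. The gap has been studied for models with a periodic mass term in \cite{BCS,KL}. This paper concerns the spectral bands. We show that no band can collapse to a point, and we prove the same for the Laplacian on a periodically perforated plane.

\subsection{Singular interactions and confinement}
Let $\Sigma$ be the Lipschitz boundary of an open set $\Omega_+\subset\dR^2$, with outer unit normal $\nu$, and put $\Omega_-=\dR^2\setminus\overline{\Omega_+}$. For $m\geq0$ and $\eta,\tau,\lambda\in\dR$ consider
\[
A_{\eta,\tau,\lambda}=\cD+m\sigma_3+\bigl(\eta+\tau\sigma_3+i\lambda(\sigma\cdot\nu)\sigma_3\bigr)\delta_\Sigma,\qquad \cD=-i\sigma\cdot\nabla .
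\]
This operator acts as $\cD+m\sigma_3$ off $\Sigma$, and the traces $\psi_\pm$ from $\Omega_\pm$ obey
\begin{equation}\label{eq:trans}
i(\sigma\cdot\nu)(\psi_+-\psi_-)+\tfrac12\bigl(\eta+\tau\sigma_3+i\lambda(\sigma\cdot\nu)\sigma_3\bigr)(\psi_++\psi_-)=0 .
\end{equation}
Behrndt, Holzmann, Stelzer, and Stenzel \cite{BHSS} developed the theory of these operators for compact Lipschitz $\Sigma$. Set $d=\eta^2-\tau^2-\lambda^2$. If $d=-4$, then $\Sigma$ is impenetrable and the operator splits into operators on $\Omega_\pm$. By \cite[Section~5.2]{BHSS} each summand is of one of two kinds. In the non-critical case it carries the quantum dot boundary condition of \cite{BFSV},
\begin{equation}\label{eq:bc}
\psi_2=i\beta\nu\psi_1,\qquad\beta\in\dR\setminus\{0\},
\end{equation}
where $\nu=\nu_1+i\nu_2$ now points out of the domain in question. The value $\beta=1$ gives the infinite mass condition. In the critical case it carries the zigzag condition, and its spectrum is determined by the Dirichlet Laplacian \cite{Schmidt}.

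\subsection{Periodic operators and flat bands}
For a periodic elliptic operator the only obstruction to absolute continuity is a flat band, that is, an eigenvalue of infinite multiplicity. Thomas \cite{Thomas} excluded flat bands for Schr\"odinger operators by taking the quasi-momentum complex and large; see \cite{Kuchment} for a survey. In the whole plane his method covers Dirac operators \cite{BS99,Danilov}, magnetic potentials and metrics \cite{BS98,Morame}, and Schr\"odinger operators with $\delta$-potentials on periodic curves \cite{BSS}.

Much less is known in the presence of a boundary. Sobolev and Walthoe \cite{SW} proved absolute continuity for planar periodic waveguides, and their result was extended in \cite{ShSu,ShSo}. These proofs begin by mapping the domain onto a straight strip, so they require it to be simply connected. Friedlander \cite{Friedlander} treated waveguides with a mirror symmetry. Holes cannot be removed by a change of variables, and a boundary condition on them is not a lower order perturbation. To the best of our knowledge, the problem has remained open for general domains with holes, even for the Dirichlet Laplacian without any potential.

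\subsection{Content of this paper}
Let $\Omega\neq\dR^2$ be a connected Lipschitz domain, periodic in one or two directions, with a bounded period cell. We prove that the following operators have purely absolutely continuous spectrum.
\begin{itemize}
\item[(a)] The Dirac operator on $\Omega$ with the condition \eqref{eq:bc} and any bounded periodic Hermitian matrix potential (Theorem~\ref{thm:dirac}).
\item[(b)] The operator $(-i\nabla-\sA)^2+V$ on $\Omega$ with periodic $\sA\in C^1$ and $V\in L^\infty$, under Dirichlet conditions, and under Neumann conditions if $\partial\Omega$ is $C^1$ (Theorem~\ref{thm:schr}).
\item[(c)] The operator $A_{\eta,\tau,0}$ with $d\neq\pm4$, if $\Sigma$ is smooth and doubly periodic (Theorem~\ref{thm:shell}).
\end{itemize}
By (b), the zigzag operator has no eigenvalue except the obvious one at $m$ or $-m$. Thus (a) and (b) determine the spectral type for all confining interactions. They also cover constant magnetic fields with rational flux (Corollary~\ref{cor:landau}). For comparison, without holes the broadening of all Landau levels was obtained in \cite{Klopp} for generic periodic potentials.

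The proofs of (a) and (b) replace the linear phase in Thomas' method by the parallel slit map $\zeta$ of $\Omega$, whose imaginary part is constant on each hole. Conjugation by $e^{t\zeta}$ then changes the boundary condition only by finitely many constant phases. These return to $1$ along a sequence $t_n\to\infty$, and along this sequence a flat band produces a nonzero solution of a limit problem. For Dirac operators an energy identity excludes such a solution. For Schr\"odinger operators the limit problem is too weak as it stands. The missing conditions come from the two tips of each slit: Laplace's method gives one at half of the tips, and the residue theorem gives one at the other half.

Holomorphic phases with critical points were introduced in the planar Calder\'on problem by Bukhgeim \cite{Bukhgeim}. Phases that are real on part of the boundary appear in \cite{IUY,GT}. The energy identity is standard for \eqref{eq:bc}; see, e.g., \cite[Section~2]{AQ}. Positivity arguments on the Schottky double are classical \cite[Chapter~VI]{Fay}. Our method is two-dimensional, and we obtain nothing in $\dR^3$.

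\subsection{Structure of the paper}
Section~\ref{sec:prelim} recalls Thomas' criterion and constructs the phase. Sections~\ref{sec:dirac} and~\ref{sec:schr} treat non-critical and critical confinement. Section~\ref{sec:shell} deals with non-confining interactions.

\subsection*{Notations}
We identify $\dR^2$ with $\dC$ and put $\partial=\frac12(\partial_1-i\partial_2)$ and $\db=\frac12(\partial_1+i\partial_2)$. The $\sigma_j$ are the Pauli matrices, so that $\cD\psi=-2i(\partial\psi_2,\db\psi_1)$. For a bounded Lipschitz domain $G$, the space $H^{1/2}_\alpha(G)$ consists of all $\psi\in H^{1/2}(G;\dC^2)$ with $\cD\psi\in L^2$. Functions smooth up to the boundary are dense in it, and the trace is bounded into $L^2(\partial G;\dC^2)$; see \cite[Section~4.1]{BHSS}. On unbounded domains, ``locally'' always means locally up to the boundary.

\section{Periodic domains, Bloch solutions, and a holomorphic phase}\label{sec:prelim}

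In this section we collect the geometric and analytic tools used in the proofs.

\subsection{Periodic domains}

\begin{definition}
Let $\Lambda\subset\dC$ be a discrete subgroup of rank one or two. A \emph{periodic domain} is a connected $\Lambda$-invariant open set $\Omega\neq\dC$ with Lipschitz boundary such that $X=\Omega/\Lambda$ is relatively compact in $\dC/\Lambda$.
\end{definition}

The boundary of $X$ consists of finitely many closed curves. Since $\Omega$ is connected, the loops in $X$ generate $\Lambda$. In rank two, a non-contractible boundary curve would have nonzero intersection number with one of these loops, which is impossible. Hence $X$ is a torus with $h\geq1$ discs removed. In rank one, $X$ is an annulus with $h\geq0$ discs removed. We call these discs and their lifts \emph{holes}. In both cases $X$ has Euler characteristic $-h$.

Near a boundary point, $\Omega$ is the image of an upper half-disc in the plane of $s=x+iy$ under a conformal map $\varphi$, which extends continuously and maps the diameter into $\partial\Omega$. These \emph{boundary charts} make $\overline X$ a compact bordered Riemann surface. We denote its Schottky double by $Y$. Conformal maps onto Lipschitz domains are H\"older continuous \cite{Pommerenke}, so for some $\delta\in(0,1)$
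\begin{equation}\label{eq:holder}
|\varphi'(s)|\leq Cy^{-1+\delta}.
\end{equation}
If $\partial\Omega$ is $C^1$, this holds for every $\delta<1$.

\subsection{Thomas' criterion}
A function $\psi$ has \emph{multiplier} $\kappa\in\operatorname{Hom}(\Lambda,\dC\setminus\{0\})$ if $\psi(\cdot+\gamma)=\kappa(\gamma)\psi$ for all $\gamma\in\Lambda$. A \emph{Bloch solution} is a nonzero solution of the eigenvalue equation which has a multiplier and belongs locally to the operator domain.

For each operator $H$ below, the Gelfand transform gives a direct integral of operators $H(k)$ on periodic functions. These extend to an entire analytic family with compact resolvent, and the kernel of $H(k)-E$ corresponds to the Bloch solutions with multiplier $e^{ik\cdot\gamma}$. We use the following standard result \cite{Thomas,Kuchment,FS}.

\begin{proposition}\label{prop:thomas}
In this situation either the spectrum of $H$ is purely absolutely continuous, or there is $E\in\dR$ such that $H\psi=E\psi$ has a Bloch solution with every multiplier.
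\end{proposition}

We call such an $E$ a \emph{flat band}.

\subsection{The phase}

\begin{lemma}\label{lem:phase}
On a periodic domain there is a nonconstant holomorphic function $\zeta=\xi+i\theta$, continuous on $\overline\Omega$, with the following properties.
\begin{itemize}
\item[(i)] $\zeta(z+\gamma)=\zeta(z)+\omega(\gamma)$, where $\omega:\Lambda\to\dC$ is additive and $\Im\omega(\Lambda)\subset\dZ$.
\item[(ii)] $\theta$ is constant on each component of $\partial\Omega$, and $d\zeta$ extends to a holomorphic differential on $Y$.
\item[(iii)] The zeros of $d\zeta$ on $Y$ are simple. They are the maximum point and the minimum point of $\xi$ on the boundary of each hole.
\item[(iv)] There are $t_n\in2\pi\dN$ with $t_n\to\infty$ such that $e^{it_n\theta}\to1$ uniformly on $\partial\Omega$ and $e^{\pm2it_n\theta}\to0$ weak-$*$ in $L^\infty(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
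A nonzero homomorphism $\ell:\Lambda\to\dR$ defines a nonzero class in $H^1(\overline X;\dR)$. Pull it back to $Y$ by the folding map, and let $\alpha$ be its harmonic representative. By uniqueness $\alpha$ is even under the reflection of $Y$. Hence $*\alpha$ is odd and vanishes along $\partial X$.

The lift of $\alpha$ to $\Omega$ is exact. So is the lift of $*\alpha$, because the homology of $\Omega$ is generated by the boundaries of the holes. A primitive $\zeta$ of $\alpha+i*\alpha$ satisfies (ii), and $\zeta(z+\gamma)=\zeta(z)+\omega(\gamma)$ with $\Re\omega=\ell$.

In rank one, the unbounded components of $\partial\Omega$ are $\Lambda$-invariant, so $\Im\omega=0$. In rank two, let $\gamma_1,\gamma_2$ generate $\Lambda$. As $\Im\omega$ depends linearly on $\ell$, we can choose $\ell\neq0$ with $\Im\omega(\gamma_1)=0$ and scale it so that $\Im\omega(\gamma_2)\in\{0,1\}$. This proves (i).

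The double has Euler characteristic $-2h$, so $d\zeta$ has $2h$ zeros, counted with multiplicity. On the boundary of each hole, $\theta$ is constant and $\xi$ has a maximum and a minimum. This accounts for $2h$ distinct zeros and proves (iii).

By (i) and (ii), $\theta$ takes finitely many values modulo $\dZ$ on $\partial\Omega$. Dirichlet's simultaneous approximation theorem gives $t_n\in2\pi\dN$ with the first property in (iv). The functions $e^{it_n\theta}$ are periodic by (i). By (iii), $\theta$ is a local coordinate function near every point of $\Omega$, so the second property follows from the Riemann--Lebesgue lemma.
\end{proof}

We also need a version of the similarity principle.

\begin{lemma}\label{lem:sim}
Let $U$ be a disc centered at $0$, let $\alpha\in L^2(U)$, and assume $|\alpha|+|f|\leq C|y|^{-1+\delta}$. Then every solution $g\in L^2(U)$ of $\db g=\alpha g+f$ is continuous. If $f=0$, then $g$ is the product of a holomorphic function and a continuous function without zeros. For fixed $\alpha$, $C$, and $\delta$, the solutions with $|g|\leq1$ are equicontinuous on compact subsets of $U$.
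\end{lemma}

\begin{proof}
We have $\int_{|s'-s|<r}|y'|^{-1+\delta}|s-s'|^{-1}\,dx'dy'\leq C_\delta r^\delta$. Hence the Cauchy transforms $Kf=\frac1{\pi s}*(f1_U)$ of all such $f$ are uniformly bounded and equicontinuous. Moreover, $p=K\alpha$ is continuous and lies in $H^1(U)$. Therefore $\db(e^{-p}g)=e^{-p}f$, and $e^{-p}g-K(e^{-p}f)$ is holomorphic. All claims follow.
\end{proof}

\section{Dirac operators with non-critical confining interactions}\label{sec:dirac}

In this section $\Omega$ is a periodic domain and $\beta\in\dR\setminus\{0\}$. Let $D_\beta$ act as $\cD$ on those $\psi\in L^2(\Omega;\dC^2)$ with $\cD\psi\in L^2$ which are locally in $H^{1/2}_\alpha$ and satisfy \eqref{eq:bc}.

\begin{lemma}\label{lem:dirac}
The following holds.
\begin{itemize}
\item[(i)] If $\phi$ is periodic and locally in $H^{1/2}_\alpha$, then
\begin{gather}
\|\phi\|_{H^{1/2}(X)}\leq C\bigl(\|\phi\|_{L^2(X)}+\|\cD\phi\|_{L^2(X)}+\|\phi\|_{L^2(\partial X)}\bigr),\label{eq:apriori}\\
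\Re(\cD\phi,\sigma_3\phi)_{L^2(X)}=\Re\int_{\partial X}i\nu\phi_1\overline{\phi_2}.\label{eq:energy}
\end{gather}
\item[(ii)] Let $F$ be holomorphic in $\Omega$ and continuous on $\overline\Omega$, and let $\psi$ be locally in $H^{1/2}_\alpha$. Then so is $\diag(F,\overline F)\psi$, and its trace is the product of the traces.
\item[(iii)] $D_\beta$ is self-adjoint. Its fibers form an entire analytic family with compact resolvent.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $G$ be a bounded Lipschitz domain and $\phi\in H^{1/2}_\alpha(G)$. Then
\[
(\cD-i)(1_G\phi)=1_G(\cD-i)\phi+i(\sigma\cdot\nu)\phi\,\delta_{\partial G}.
\]
The free resolvent maps $L^2$ into $H^1$. By \cite[Lemma~4.2]{BHSS} it maps $L^2$-densities on $\partial G$ boundedly into $H^{1/2}_\alpha(G)$. This gives \eqref{eq:apriori} on $G$, and a partition of unity gives it on $X$. For smooth $\phi$ the left side of \eqref{eq:energy} equals $\Re\int_X2i\,\db(\phi_1\overline{\phi_2})$. So \eqref{eq:energy} follows from the divergence theorem and density.

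(ii) We may assume that $\psi$ is supported in a small set in which $\Omega$ is a Lipschitz subgraph. Small translates $F_j$ of $F$ in the direction of the subgraph are holomorphic near this support and converge to $F$ uniformly. We have $\cD\diag(F_j,\overline{F_j})\psi=\diag(\overline{F_j},F_j)\cD\psi$. By the estimate on $G$, the functions $\diag(F_j,\overline{F_j})\psi$ form a Cauchy sequence in $H^{1/2}_\alpha$.

(iii) Near each point, $\Omega$ coincides with a bounded Lipschitz domain $G$. The operator on $G$ with the condition \eqref{eq:bc} is self-adjoint by \cite[Proposition~5.13]{BHSS}. Smooth cut-off functions preserve the domains and have bounded commutators with $\cD$. Hence compactly supported functions form a core of $D_\beta$, and a partition of unity shows that $D_\beta$ is symmetric. A cut-off of an element of $\dom D_\beta^*$ lies in the domain of the adjoint on $G$, so $D_\beta$ is self-adjoint. The same argument applies on $X$. The fibers are $D_\beta(0)+\sigma\cdot k$, and their resolvents are compact by \eqref{eq:bc}, \eqref{eq:energy}, and \eqref{eq:apriori}.
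\end{proof}

\begin{theorem}\label{thm:dirac}
Let $\Omega$ be a periodic domain, let $\beta\in\dR\setminus\{0\}$, and let $V\in L^\infty(\Omega;\dC^{2\times2})$ be periodic and Hermitian. Then the spectrum of $D_\beta+V$ is purely absolutely continuous.
\end{theorem}

\begin{proof}
Suppose that $E$ is a flat band. Take $\zeta$ and $t_n$ from Lemma~\ref{lem:phase}, and let $\psi_n$ be a Bloch solution with multiplier $e^{t_n\Re\omega}$. Put
\[
\phi_n=\diag\bigl(e^{-t_n\zeta},e^{-t_n\overline\zeta}\bigr)\psi_n .
\]
This function is periodic by Lemma~\ref{lem:phase}(i) and locally in $H^{1/2}_\alpha$ by Lemma~\ref{lem:dirac}(ii). We normalize it by $\|\phi_n\|_{L^2(X)}=1$. With $V'$ denoting the off-diagonal part of $V$, it satisfies
\begin{equation}\label{eq:conj}
(\cD+V')\phi_n=R_n\phi_n,\quad R_n=\diag\bigl((E-V_{11})e^{2it_n\theta},(E-V_{22})e^{-2it_n\theta}\bigr),
\end{equation}
and $\phi_{n,2}=i\beta\nu e^{2it_n\theta}\phi_{n,1}$ on $\partial\Omega$. The Hermitian matrix $V'$ anticommutes with $\sigma_3$, so \eqref{eq:energy} gives
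\begin{equation}\label{eq:trace}
\beta\int_{\partial X}\cos(2t_n\theta)\,|\phi_{n,1}|^2=\Re(R_n\phi_n,\sigma_3\phi_n)_{L^2(X)} .
\end{equation}

For large $n$ we have $\cos(2t_n\theta)\geq\frac12$ on $\partial X$, so the traces of $\phi_n$ are bounded in $L^2(\partial X)$. By \eqref{eq:apriori} and \eqref{eq:conj}, a subsequence converges in $L^2(X)$ to some $\phi$ of norm one. Since $R_n\to0$ weak-$*$, we get $R_n\phi_n\to0$ weakly in $L^2(X)$. Now \eqref{eq:trace} shows that the traces of $\phi_n$ tend to zero in $L^2(\partial X)$.

Extend $\phi$ and $V'$ by zero outside $\Omega$. Test \eqref{eq:conj} with a function in $C_0^\infty(\dR^2;\dC^2)$, integrate by parts, and let $n\to\infty$. This yields $(\cD+V')\phi=0$ in all of $\dR^2$. Thus $\phi_1$ and $\overline{\phi_2}$ solve equations $\db g=\alpha g$ with bounded $\alpha$, and they vanish on the nonempty open set $\dR^2\setminus\overline\Omega$. By Lemma~\ref{lem:sim} they vanish identically, a contradiction. Proposition~\ref{prop:thomas} completes the proof.
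\end{proof}

\section{Critical confinement and Schr\"odinger operators on perforated domains}\label{sec:schr}

In this section $\Omega$ is again a periodic domain. Let $V\in L^\infty(\Omega;\dR)$ be periodic, and let $\sA$ be a real periodic vector potential of class $C^1$ near $\overline\Omega$. We write $H_\epsilon$ for the form realization of $(-i\nabla-\sA)^2+V$. The value $\epsilon=-1$ stands for Dirichlet conditions. The value $\epsilon=1$ stands for Neumann conditions, and in this case \emph{we assume that $\partial\Omega$ is $C^1$}. The fibers of $H_\epsilon$ form an analytic family of type (B) with compact resolvent.

\subsection{Reflection across the boundary}
By Lemma~\ref{lem:phase}, every $p\in\overline\Omega$ is the center of a chart $s=x+iy$ in which
\begin{equation}\label{eq:normal}
\zeta=\zeta(p)\pm s\qquad\text{or}\qquad\zeta=\zeta(p)\pm s^2 .
\end{equation}
For $p\in\partial\Omega$ this is a boundary chart. The second form occurs only at the zeros of $d\zeta$, with the sign $+$ at the minima and $-$ at the maxima. We fix finitely many such charts, including those at the zeros, whose concentric discs of one third the radius cover $\overline X$.

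In a chart $z=\varphi(s)$ put $\varrho=|\varphi'|^2$. We pull back $\sA$ as a one-form $\sA_1dx+\sA_2dy$ and set
\[
\nabla_j=\partial_j-i\sA_j,\qquad\partial_\sA=\tfrac12(\nabla_1-i\nabla_2),\qquad\db_\sA=\tfrac12(\nabla_1+i\nabla_2).
\]
In a boundary chart we extend everything to the full disc. The functions $\varrho$, $V$, and $\sA_1$ are extended evenly in $y$, the function $\sA_2$ oddly, and $\zeta$ by \eqref{eq:normal}. A Bloch solution is extended by $u(\bar s)=\epsilon u(s)$. Then
\begin{equation}\label{eq:reflect}
(\db_\sA u)(s)=\epsilon(\partial_\sA u)(\bar s).
\end{equation}
We have $\sA_j\in L^2$ and $\varrho\in L^1$. By \eqref{eq:holder}, for some $\delta\in(0,1)$,
\begin{equation}\label{eq:weights}
|\sA_j|\leq C|y|^{-1+\delta},\qquad
\varrho\leq\begin{cases}C|y|^{-2+\delta},&\epsilon=-1,\\ C|y|^{-1+\delta},&\epsilon=1.\end{cases}
\end{equation}

\begin{lemma}\label{lem:reg}
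Let $u$ be a Bloch solution at energy $E$. In each chart, $u$, $\partial_\sA u$, and $\db_\sA u$ are continuous on the full disc, and
\begin{equation}\label{eq:first}
\db_\sA(\partial_\sA u)=W_1u,\qquad\partial_\sA(\db_\sA u)=W_2u
\end{equation}
in the sense of distributions. Here $W_1,W_2$ do not depend on $u$ and satisfy $|W_j|\leq C\varrho$.
\end{lemma}

\begin{proof}
By De Giorgi's theorem, $u$ is continuous on $\overline\Omega$, and it vanishes on $\partial\Omega$ if $\epsilon=-1$. Only boundary charts need comment. The Dirichlet integral is conformally invariant, so the extended function $u$ lies in $H^1_{\rm loc}$. Splitting test functions into even and odd parts shows two things. First, $(\nabla_1^2+\nabla_2^2)u=\varrho(V-E)u$ holds weakly in the full disc. Second, $B=\partial_1\sA_2-\partial_2\sA_1$ has no singular part on the axis, so $|B|\leq C\varrho$. Since $[\nabla_1,\nabla_2]=-iB$, we obtain \eqref{eq:first} with $4W_{1,2}=\varrho(V-E)\mp B$.

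By Lemma~\ref{lem:sim}, applied to $\partial_\sA u$ and to the conjugate of $\db_\sA u$, it remains to show that $\varrho|u|\leq C|y|^{-1+\delta/2}$ locally. For $\epsilon=1$ this follows from \eqref{eq:weights}.

Let $\epsilon=-1$, and suppose that $|u|\leq Cy^\gamma$ locally for $y>0$, which is true for $\gamma=0$. Let $0<\gamma'<1$ with $\gamma'\leq\gamma+\delta$. Kato's inequality gives $\Delta|u|\geq-Cy^{\gamma'-2}$. For real $x_0$ and $0<y\leq1$ the function
\[
v=y^{\gamma'}+\tfrac18\gamma'(1-\gamma')|s-x_0|^2
\]
satisfies $\Delta v\leq-\frac12\gamma'(1-\gamma')y^{\gamma'-2}$. The maximum principle on a half-disc of fixed radius centered at $x_0$ gives $|u|\leq Cv$, and hence $|u(x_0+iy)|\leq Cy^{\gamma'}$. After finitely many steps we reach $\gamma'=1-\delta/2$, which suffices by \eqref{eq:weights}.
\end{proof}

\subsection{The limit problem}
Assume from now on that $E$ is a flat band. Fix a unitary multiplier $\chi$, and let $u_n$ be a Bloch solution with multiplier $\chi e^{t_n\Re\omega}$. In each chart put
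\[
w_n=e^{-t_n\xi}u_n,\qquad a_n=e^{-t_n\zeta}\partial_\sA u_n,\qquad b_n=e^{-t_n\overline\zeta}\,\db_\sA u_n .
\]
Then $a_n\,ds$ and $b_n\,d\bar s$ are globally defined continuous forms on $\overline\Omega$ with multiplier $\chi$. They do not both vanish. Otherwise $|u_n|$ would be constant, which is impossible as $\Re\omega\neq0$. We normalize $u_n$ by
\begin{equation}\label{eq:norm}
\max_{\overline X}\bigl(|a_n\,ds|+|b_n\,d\bar s|\bigr)=1,
\end{equation}
where lengths are taken in a fixed smooth metric on $Y$.

\begin{lemma}\label{lem:limit}
We have $|w_n|\leq Ct_n^{-1/2}$. Along a subsequence, $a_n\to a$ and $b_n\to b$ uniformly near the center of each chart and on $\overline X$. The limits are not both zero, they have multiplier $\chi$, and
\begin{equation}\label{eq:limit}
\db_\sA a=0,\qquad\partial_\sA b=0,\qquad b(s)=\epsilon a(\bar s)\ \text{ in boundary charts}.
\end{equation}
\end{lemma}

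\begin{proof}
Write $t=t_n$. By \eqref{eq:norm}, \eqref{eq:reflect}, and the diamagnetic inequality,
\begin{equation}\label{eq:lip}
\bigl|\nabla|u_n|\bigr|\leq Ce^{t\xi}
\end{equation}
in each chart. Let $M$ be the maximum of the periodic function $|w_n|$, attained at a point $s_0$ in the inner third of a chart. By \eqref{eq:normal}, the function $\xi-\xi(p)$ equals $\pm x$ or $\pm(x^2-y^2)$. Hence, for large $t$, there is a horizontal or vertical segment of length $t^{-1/2}$ starting at $s_0$ along which $\xi$ decreases monotonically by at least $1/t$. It may cross the axis. Integrating \eqref{eq:lip} along it gives
\[
M\leq e^{-1}M+Ct^{-1/2},
\]
which proves the first claim.

Now let $\epsilon=-1$ and consider a boundary chart. On the vertical segment from $x$ to $x+iy$ the function $\xi$ varies by at most $y^2$, and $u_n(x)=0$. So \eqref{eq:lip} gives $|w_n|\leq C|y|$ for $|y|\leq t^{-1/2}$. Therefore $|w_n|\leq C\min(|y|,t^{-1/2})$. For both values of $\epsilon$ it follows from \eqref{eq:first} and \eqref{eq:weights} that
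\[
|\db_\sA a_n|+|\partial_\sA b_n|\leq C\varrho|w_n|\leq Ct^{-\delta/4}|y|^{-1+\delta/2}.
\]
By Lemma~\ref{lem:sim} and the Arzel\`a--Ascoli theorem, a subsequence of $(a_n,b_n)$ converges uniformly on the inner third of each chart. The limit satisfies \eqref{eq:norm} and the two equations in \eqref{eq:limit}. In a boundary chart centered at $p$, formulas \eqref{eq:normal} and \eqref{eq:reflect} give $b_n(s)=\epsilon e^{2it\theta(p)}a_n(\bar s)$. The last relation in \eqref{eq:limit} now follows from Lemma~\ref{lem:phase}(iv).
\end{proof}

The next lemma supplies the conditions at the tips of the slits.

\begin{lemma}\label{lem:tips}
The functions $a$ and $b$ vanish at every zero of $d\zeta$.
\end{lemma}

\begin{proof}
\emph{Step 1: half of the zeros.} Let $p$ be a zero of $d\zeta$. Put $e=i$ if $p$ is a minimum and $e=e^{i\pi/8}$ if $p$ is a maximum. On the line $s=er$, $|r|\leq r_0$, we have $\zeta=\zeta(p)-\mu r^2$, where $\mu=1$ or $\mu=e^{i\pi/4}$, respectively. The line is transversal to the axis. So by \eqref{eq:weights} the integral $\Phi(r)$ of $\sA$ from $0$ to $er$ is continuous, with $\Phi(0)=0$. Since
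\[
\frac d{dr}\bigl(e^{-i\Phi}u_n\bigr)=e^{-i\Phi}\bigl(e\,\partial_\sA u_n+\bar e\,\db_\sA u_n\bigr),
\]
we obtain, with $t=t_n$,
\[
e^{-t\xi(p)}\bigl[e^{-i\Phi}u_n\bigr]_{r=-r_0}^{r=r_0}
=\int_{-r_0}^{r_0}e^{-i\Phi}\Bigl(e\,e^{it\theta(p)}e^{-t\mu r^2}a_n+\bar e\,e^{-it\theta(p)}e^{-t\bar\mu r^2}b_n\Bigr)dr .
\]
The left side is $O(e^{-tr_0^2\Re\mu})$ because $w_n$ is bounded. Multiply by $\sqrt{t/\pi}$ and let $n\to\infty$. Uniform convergence of $a_n,b_n$ and $e^{it_n\theta(p)}\to1$ give
\[
e\,\mu^{-1/2}a(0)+\bar e\,\bar\mu^{-1/2}b(0)=0 .
\]
Thus $b(0)=a(0)$ at the minima and $b(0)=-a(0)$ at the maxima. But $b(0)=\epsilon a(0)$ by \eqref{eq:limit}. Hence $a$ and $b$ vanish at all minima if $\epsilon=-1$, and at all maxima if $\epsilon=1$.

\emph{Step 2: the other half.} Consider $q=a\,\overline b\,ds^2$. It is periodic since $|\chi|=1$. It is holomorphic by \eqref{eq:limit}, as the vector potential cancels in the product. On the boundary it equals $\epsilon|a|^2ds^2$ and is therefore real. So $q$ extends to a holomorphic quadratic differential on $Y$, and $q/d\zeta$ is a meromorphic differential on $Y$. At a zero where $\zeta=\zeta(p)\pm s^2$, its residue is $\pm\frac\epsilon2|a(0)|^2$. By Step~1 all nonzero residues have the same sign. Their sum is zero, so all of them vanish.
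\end{proof}

\subsection{Absolute continuity}

\begin{theorem}\label{thm:schr}
Let $\Omega$ be a periodic domain, and let $\sA$ and $V$ be as above. Then $(-i\nabla-\sA)^2+V$ with Dirichlet conditions has purely absolutely continuous spectrum. If $\partial\Omega$ is $C^1$, the same holds with Neumann conditions.
\end{theorem}

\begin{proof}
Suppose that $E$ is a flat band. For a unitary multiplier $\chi$, take $a,b$ from Lemma~\ref{lem:limit} and put
\[
F=a/\zeta'(s),\qquad G=b/\overline{\zeta'(s)} .
\]
These functions do not depend on the chart and have multiplier $\chi$. By Lemma~\ref{lem:sim}, each of $a$ and $\overline b$ is locally a holomorphic function times a continuous function without zeros. The zeros of $\zeta'$ are simple, so Lemma~\ref{lem:tips} shows that $F$ and $G$ are continuous on $\overline\Omega$. Moreover, $G=\epsilon F$ on $\partial\Omega$.

The product $F\overline G=q/d\zeta^2$ is a holomorphic function on $Y$, hence a constant $c$. On the boundary we have $\epsilon|F|^2=c$. If $c=0$, then $a$ and $b$ vanish on the boundary. By \eqref{eq:limit} and Lemma~\ref{lem:sim} they then vanish identically, contrary to Lemma~\ref{lem:limit}. So $c\neq0$.

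After scaling, we have found for every unitary $\chi$ a continuous function $F_\chi$ on $\overline\Omega$ with multiplier $\chi$ such that
\[
F_\chi\neq0\ \text{ on }\overline\Omega,\qquad\db_\sA F_\chi=0\ \text{ in }\Omega,\qquad|F_\chi|=1\ \text{ on }\partial\Omega .
\]
Take $\chi\neq\chi'$. The quotient $F_{\chi'}/F_\chi$ is holomorphic and has no zeros. The logarithm of its modulus is harmonic on $X$ and vanishes on $\partial X$. Hence the quotient is constant on the connected set $\Omega$, which forces $\chi=\chi'$. This contradiction and Proposition~\ref{prop:thomas} prove the theorem.
\end{proof}

We now return to the critical confining interactions. Following \cite{Schmidt} and \cite[Proposition~5.14]{BHSS}, the zigzag operator is
\[
Z=\begin{pmatrix}m&T^*\\T&-m\end{pmatrix},\qquad T=-2i\db,\quad\dom T=H^1_0(\Omega).
\]
The other zigzag condition is obtained by exchanging the roles of the two components, which replaces the eigenvalue $-m$ below by $m$.

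\begin{corollary}\label{cor:zigzag}
On a periodic domain, the only eigenvalue of $Z$ is $-m$, with the infinite-dimensional eigenspace $\{0\}\oplus\ker T^*$. On the orthogonal complement the spectrum of $Z$ is purely absolutely continuous.
\end{corollary}

\begin{proof}
The operator $T^*T$ is the Dirichlet Laplacian, and $T$ is injective. By the polar decomposition of $T$, the restriction of $Z$ to the orthogonal complement is unitarily equivalent to $(m^2+T^*T)^{1/2}\oplus\bigl(-(m^2+T^*T)^{1/2}\bigr)$. Now apply Theorem~\ref{thm:schr}. The space $\ker T^*$ contains $(\bar z-\bar z_0)^{-j}$ for all $j\geq2$ and $z_0\notin\overline\Omega$.
\end{proof}

\begin{remark}\label{rem:conf}
Let $\Omega_+$ be any doubly periodic open set with Lipschitz boundary $\Sigma$, and let $d=-4$. Then $A_{\eta,\tau,\lambda}$ is the orthogonal sum of operators $D_\beta+m\sigma_3$ or zigzag operators on the components of $\dR^2\setminus\Sigma$. An unbounded component is a periodic domain with respect to its stabilizer in $\Lambda$, and a bounded one contributes eigenvalues. Hence Theorem~\ref{thm:dirac} and Corollary~\ref{cor:zigzag} determine the spectral type for all confining interactions.
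\end{remark}

\begin{corollary}\label{cor:landau}
Let $\Omega$ be a periodic domain with $\Lambda$ of rank two. Let $B$ be a smooth periodic magnetic field on $\dR^2$, for instance a constant one, whose flux through a period cell lies in $2\pi\mathbb Q$. Let $\sA$ be a smooth potential on $\dR^2$ with $\curl\sA=B$. Then the conclusion of Theorem~\ref{thm:schr} holds for this $\sA$, and that of Theorem~\ref{thm:dirac} holds with $\cD$ replaced by $\sigma\cdot(-i\nabla-\sA)$.
\end{corollary}

\begin{proof}
Passing to a sublattice, we may assume that the flux is $2\pi N$ with $N\in\dZ$. Choose $z_0\notin\overline\Omega$. The periodic distribution $B-2\pi N\sum_\gamma\delta_{z_0+\gamma}$ has mean zero. So it is the curl of a periodic potential $\sA'$, which is smooth near $\overline\Omega$. There $\sA-\sA'$ is a closed form with periods in $2\pi\dZ$. The two potentials are therefore gauge equivalent on $\Omega$, and the theorems apply to $\sA'$.
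\end{proof}

\section{Non-confining interactions supported on smooth curves}\label{sec:shell}

In this section $\Lambda$ has rank two, $\Omega_+$ is a $\Lambda$-invariant open set with $C^\infty$ boundary $\Sigma$, and $\lambda=0$. Write $[\psi]=\psi_+-\psi_-$ and $\{\psi\}=\psi_++\psi_-$. Then \eqref{eq:trans} reads
\begin{equation}\label{eq:jump}
[\psi_1]=\tfrac i2(\eta-\tau)\,\overline\nu\{\psi_2\},\qquad[\psi_2]=\tfrac i2(\eta+\tau)\,\nu\{\psi_1\}.
\end{equation}
We define $A_{\eta,\tau,0}$ on the functions that are locally in $H^{1/2}_\alpha$ on both sides of $\Sigma$, satisfy \eqref{eq:jump}, and have $\psi,\cD\psi\in L^2(\dR^2\setminus\Sigma)$. For $d\neq4$ it is self-adjoint and its fibers have compact resolvent. This follows from \cite[Lemma~5.9]{BHSS} by the localization in Lemma~\ref{lem:dirac}(iii).

Here a linear phase suffices. By Sard's theorem and compactness, the regular values of the tangent direction on $\Sigma/\Lambda$ form a nonempty open set. This set contains a lattice direction. Hence we can choose $\zeta=cz=\xi+i\theta$ with $\theta(\Lambda)\subset\dZ$ such that $\theta'$ has finitely many zeros on $\Sigma/\Lambda$. The prime denotes the arc length derivative along the positively oriented boundary of $\Omega_+$.

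\begin{lemma}\label{lem:rh}
Let $d\neq\pm4$. There is a unitary multiplier $\chi_0$ with the following property. Suppose that $F$ is holomorphic off $\Sigma$, that $(F,0)$ is locally in $H^{1/2}_\alpha$ on both sides, that $F$ has a unitary multiplier $\chi\neq\chi_0$, and that $[F]=\frac d4\sgn(\theta')\{F\}$. Then $F=0$.
\end{lemma}

\begin{proof}
The jump condition says $F_+=\rho^{\sgn\theta'}F_-$ with $\rho=(4+d)/(4-d)$. Changing the sign of $F$ in $\Omega_-$ if necessary, we may assume $\rho>0$.

Solving a $\db$-equation on the torus gives a function $L$, holomorphic off $\Sigma$, with $[L]=\sgn(\theta')\log\rho$. It is the sum of a periodic function and a multiple of $\bar z$. Adding a multiple of $z$, we arrange that $e^L$ has a unitary multiplier $\chi_0$. Locally, $L$ differs by a holomorphic function from the Cauchy integral of a real piecewise constant density. Its singularities at the zeros of $\theta'$ are thus imaginary multiples of logarithms, and $\Re L$ is bounded.

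The function $e^{-L}F$ is locally square integrable and has no jump away from the zeros of $\theta'$. Hence it is entire. Its modulus is periodic, so it is constant. Its multiplier is $\chi/\chi_0\neq1$, so it vanishes.
\end{proof}

\begin{theorem}\label{thm:shell}
Let $\eta^2-\tau^2\neq\pm4$, and let $V$ be a bounded periodic real diagonal matrix potential. Then the spectrum of $A_{\eta,\tau,0}+V$ is purely absolutely continuous.
\end{theorem}

\begin{proof}
We absorb $m\sigma_3$ into $V$ and suppose that $E$ is a flat band. Fix a unitary $\chi\notin\{1,\chi_0,\overline{\chi_0}\}$ and put $t_n=2\pi n$. Take Bloch solutions $\psi_n$ with multiplier $\chi e^{t_n\xi}$, and define $\phi_n$ as in the proof of Theorem~\ref{thm:dirac}. Then $\phi_n$ has multiplier $\chi$ and solves $\cD\phi_n=R_n\phi_n$ off $\Sigma$. With $\mu_n=\overline\nu e^{-2it_n\theta}$, condition \eqref{eq:jump} becomes
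\begin{equation}\label{eq:jumpn}
[\phi_{n,1}]=\tfrac i2(\eta-\tau)\mu_n\{\phi_{n,2}\},\qquad[\phi_{n,2}]=\tfrac i2(\eta+\tau)\overline{\mu_n}\{\phi_{n,1}\}.
\end{equation}
We normalize by $\|\phi_n\|_{L^2(\dC/\Lambda)}+\|[\phi_n]\|_{L^2(\Sigma/\Lambda)}=1$.

Since $\chi\neq1$, the operators $\db$ and $\partial$ are invertible on distributions with multiplier $\chi$. Their Green functions differ from the Cauchy kernels by smooth functions. So $\phi_n$ is the sum of the volume potential of $R_n\phi_n$ and a Cauchy integral of $[\phi_n]$. In particular, $\phi_n$ is bounded in $H^{1/2}$ on both sides of $\Sigma$. Along a subsequence, $\phi_n\to\phi$ in $L^2$, $R_n\phi_n\to0$ weakly, and $[\phi_n]\to[\phi]$ weakly. The functions $\phi_1$ and $\overline{\phi_2}$ are holomorphic off $\Sigma$.

The volume potentials tend to zero weakly in $H^1$, so their traces tend to zero in $L^2(\Sigma/\Lambda)$. The Plemelj formulas therefore give
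\begin{equation}\label{eq:plemelj}
\{\phi_{n,1}\}=(S+K_1)[\phi_{n,1}]+o(1),\qquad\{\phi_{n,2}\}=(-S+K_2)[\phi_{n,2}]+o(1)
\end{equation}
in $L^2(\Sigma/\Lambda)$. Here $K_1,K_2$ are compact, and $S$ is the unitary involution that multiplies each arc length Fourier mode by the sign of its frequency, with $\sgn0=1$.

Multiplication by $\overline{\mu_n}$ shifts local frequencies by $2t_n\theta'$. Non-stationary phase shows that
\[
\mu_nS\overline{\mu_n}\to\sgn(\theta'),\qquad\overline{\mu_n}S\mu_n\to-\sgn(\theta')
\]
on smooth functions supported away from the zeros of $\theta'$. By density these self-adjoint operators converge strongly. Also $\mu_n\to0$ weak-$*$. Combining \eqref{eq:jumpn} and \eqref{eq:plemelj}, we find
\[
[\phi_{n,1}]=\tfrac d4\,\mu_nS\overline{\mu_n}\{\phi_{n,1}\}+\tfrac i2(\eta-\tau)\mu_nK_2[\phi_{n,2}]+o(1).
\]
The sequence $K_2[\phi_{n,2}]$ converges strongly, so the middle term tends to zero weakly. In the weak limit we get $[\phi_1]=\frac d4\sgn(\theta')\{\phi_1\}$. In the same way, $[\phi_2]=\frac d4\sgn(\theta')\{\phi_2\}$. Lemma~\ref{lem:rh}, applied to $\phi_1$ and $\overline{\phi_2}$, gives $\phi=0$.

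Hence $\phi_n\to0$ in $L^2$ and $K_j[\phi_{n,j}]\to0$. Taking norms in \eqref{eq:jumpn} and \eqref{eq:plemelj} yields
\[
\|[\phi_{n,1}]\|=\tfrac12|\eta-\tau|\,\|[\phi_{n,2}]\|+o(1),\qquad\|[\phi_{n,2}]\|=\tfrac12|\eta+\tau|\,\|[\phi_{n,1}]\|+o(1).
\]
As $|d|\neq4$, both norms tend to zero. This contradicts the normalization.
\end{proof}

\begin{remark}
For $\lambda=0$, non-critical strengths $d\neq4$, and smooth doubly periodic $\Sigma$, Theorem~\ref{thm:shell} and Remark~\ref{rem:conf} give a complete answer. The spectrum of $A_{\eta,\tau,0}$ is purely absolutely continuous unless $d=-4$ and $\dR^2\setminus\Sigma$ has a bounded component. The critical value $d=4$ is of a different nature: a single straight line already produces an eigenvalue of infinite multiplicity \cite{BHT}. We have not treated non-confining interactions with $\lambda\neq0$ or on curves with corners.
\end{remark}

\end{document}
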